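# The complexity of calibrated forecasting

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ignorant forecaster can pass the calibration test once there is enough data. We determine how much is enough. With $d$ outcomes and accuracy $\varepsilon$, the logarithm of the number of rounds needed is $\min\{1/\varepsilon,\sqrt d\}$, up to factors polylogarithmic in $d/\varepsilon$. In the two extreme regimes we find it up to a constant factor: $d^{\Theta(1/\varepsilon)}$ rounds are needed when $d$ is large, and $(1/\varepsilon)^{\Theta(d)}$ when $\varepsilon$ is small.

## 1. Introduction

Pomatto, Al-Najjar and Sandroni [1] ask when data can discredit a strategic forecaster who knows nothing. Their answer, like earlier manipulability theorems, is qualitative. The subject began with Foster and Vohra's discovery that such a forecaster can eventually pass the calibration test [2]. We study how long this takes.

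In round $t$ a forecaster chooses $p_t$ in the simplex $\Delta_d$. Simultaneously, Nature chooses $y_t\in\{e_1,\dots,e_d\}$. Both may randomize and use the past. The calibration error is
$$\mathrm{Cal}=\sum_p\Big\|\sum_{t\le T:\,p_t=p}(y_t-p)\Big\|_1 .$$
Let $V_d(T)$ be its minimax expected value, and put
$$T^*(d,\varepsilon)=\min\{T:V_d(T)\le\varepsilon T\}.$$

### Previous results

The dependence on $d$ was raised by Abernethy and Mannor [3] and by Hazan and Kakade [4]. The best bounds I know of are the following.

- **Upper bounds.** Classical methods give $T^*\le(1/\varepsilon)^{O(d)}$, and error $\tilde O_d(T^{1-1/(d+1)})$ [2, 5]. Peng [6] proved $T^*\le d^{\tilde O(1/\varepsilon^2)}$. Fishelson and Mohri [7] recently improved this to $d^{O(1/\varepsilon)}$.
- **Lower bounds.** Peng [6] proved $T^*\ge d^{\tilde\Omega(\log(1/\varepsilon))}$ for $\varepsilon>2^{-d^{1/3}}$, and asked to close the gap. Fishelson, Golowich, Mohri and Schneider [8] proved $\log T^*\ge c\min\{d^{1/14},\varepsilon^{-1/6}\}$.
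- **Fixed $d$.** For $d=2$ the error lies between $\Omega(T^{0.543})$ [9] and $O(T^{0.663})$ [10]. It was open whether $O_d(T^{1-\delta})$ is attainable with $\delta$ independent of $d$; see [11].

### New results

Below, $c$ and $C$ are positive absolute constants that may change from line to line.

**Main Theorem.** *Let $d\ge2$ and $0<\varepsilon\le c$. Then*
$$c\min\{1/\varepsilon,\sqrt d\}\ \le\ \log T^*(d,\varepsilon)\ \le\ \min\{1/\varepsilon,\sqrt d\}\,\log^C(d/\varepsilon).$$
*Moreover:*

1. *If $d\ge\varepsilon^{-3}$, then $T^*=d^{\Theta(1/\varepsilon)}$.*
2. *If $\varepsilon\le2^{-d}$, then $T^*=(1/\varepsilon)^{\Theta(d)}$.*
3. *For $d\ge4$ and all $T$, we have $V_d(T)\ge C^{-d}\,T^{1-8/(d-3)}$.*

Thus each known upper bound is optimal, up to a polynomial, in its own regime, and the optimal error exponent is $1-\Theta(1/d)$. Between the regimes both are far from optimal. At $\varepsilon=1/d$ they give $\exp(O(d\log d))$, whereas the truth is $\exp(\tilde\Theta(\sqrt d))$.

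The Main Theorem follows from three results.

**Theorem 1.** *For $\varepsilon\le c$, we have $\log T^*(d,\varepsilon)\le\sqrt d\,\log^C(d/\varepsilon)$. This holds even if Nature may choose any $y_t\in\Delta_d$.*

**Theorem 2.** *If $H\ge2$ and $L\ge1$ are integers, $d\ge200H^3L^2$ and $T\le H^L$, then $V_d(T)\ge T/(2L)$.*

**Theorem 3.** *If $b\ge2$ and $m\ge1$ are integers, $d\ge2m+2$ and $T\le b^{m^2}$, then $V_d(T)\ge(Cb)^{-4m}T$.*

In both lower bounds, Nature uses a fixed stochastic process whose law the forecaster may know.

*Proof of the Main Theorem.* The upper bounds are Theorem 1 and [2, 5, 7]. Randomizing the last outcome gives $V_d(T)\ge1$, so $T^*\ge1/\varepsilon$. This handles bounded $d$ in the displayed inequality and in (2).

For the displayed lower bound, use Theorem 2 with $H=2$ and $L=\lfloor\min\{1/(3\varepsilon),\sqrt d/40\}\rfloor$. For (1), take $L=\lfloor1/(3\varepsilon)\rfloor$ and $H=\lfloor(d/(200L^2))^{1/3}\rfloor=d^{\Omega(1)}$.

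For (2), use Theorem 3 with $m=\lfloor cd\rfloor$ and $b=\lfloor\varepsilon^{-1/(8m)}\rfloor$. For (3), take $m=\lfloor d/2\rfloor-1$ and $b=\max\{2,\lceil T^{1/m^2}\rceil\}$. ∎

The three proofs are independent, and each has its own notation.

## 2. Many outcomes: proof of Theorem 2

We use a variant of Peng's random tree [6], with a new analysis.

Take the complete $H$-ary tree of depth $L$. Give each non-root node an independent uniform label in $[d]$. Round $t$ corresponds to the $t$-th leaf. Its outcome is the label of a uniformly random one of the $L$ non-root nodes on the path to that leaf.

Fix a round $s$. Call a label $a$ *heavy* if $p_s(a)>1/(8HL^2)$, and *light* otherwise. The fraction of heavy labels is at most
$$\delta=8HL^2/d\le1/(25H^2).$$
Call a non-root node *new* if all leaves below it are at least $s$. The labels of new nodes are independent of $p_s$.

Explore the new nodes as follows. Examine the topmost ones, of which there are at most $HL$. Whenever an examined node has a heavy label, examine its children. Let $F_s$ be the set of light labels found.

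If the exploration finds $L$ heavy nodes, it does so within its first $2HL$ examinations. This has probability at most
$$\binom{2HL}{L}\delta^L\le(2eH\delta)^L\le(4H)^{-L}.$$
Otherwise $|F_s|\le2HL$, and so $p_s(F_s)\le1/(4L)$. By a union bound, this last inequality holds for all $s\le T$ except with probability $4^{-L}\le1/(4L)$.

Let $s(t)$ be the first round with forecast $p_t$. The label of leaf $t$ is independent of $p_t$, so it is light with probability at least $1-\delta$. In that case, the exploration for $s(t)$ examines the topmost new node with a light label on the path to $t$. The depth sampled in round $t$ is independent of the labels and of $p_1,\dots,p_t$. Hence
$$\Pr(y_t\in F_{s(t)})\ge(1-\delta)/L.$$

The set $F_{s(t)}$ is the same for all rounds with the same forecast, and each error vector has coordinate sum zero. Therefore
$$\mathbb E\,\mathrm{Cal}\ge2\sum_t\mathbb E\big[\mathbf 1\{y_t\in F_{s(t)}\}-p_t(F_{s(t)})\big]\ge2T\Big(\frac{1-\delta}L-\frac1{2L}\Big)\ge\frac T{2L}.\qquad∎$$

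## 3. High accuracy: proof of Theorem 3

The conditional means will run through nested faces of a polytope. Each face is abandoned at an unpredictable time, after which errors made inside it are expensive to cancel.

### The polytope

Put $n=b^m$, $\rho=1/(20b)$ and $\sigma=\rho^{2m}$. By a volume argument, the unit ball of $\mathbb R^m$ contains points $z_1,\dots,z_n$ at pairwise distances at least $1/b$. For a node $v=(i_1,\dots,i_k)$ of the $n$-ary tree of depth $m$, set
$$c_v=\sum_{j\le k}\rho^{j-1}z_{i_j}.$$
Descendants of $v$ have centers within $2\rho^k$ of $c_v$. Distinct nodes of depth $k$ have centers at least $16\rho^k$ apart.

For a leaf $\lambda$, let $\lambda|k$ be its ancestor of depth $k$. Give $\lambda$ the following $2m$ features: the coordinates of $c_\lambda$, and the numbers $|c_\lambda-c_{\lambda|k}|^2$ for $0\le k<m$. Each feature lies in $[-4,4]$.

Define $x_\lambda\in\Delta_{2m+1}$ by giving each feature $f$ a coordinate $(f+12)/(32m)$, with the remainder in the last coordinate. All coordinates of $x_\lambda$ are at most $1/2$.

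For $v$ of depth $k$, the expression
$$\phi_v(x_\lambda)=|c_\lambda-c_v|^2-|c_\lambda-c_{\lambda|k}|^2$$
is affine in the features. It therefore extends to an affine function on $\Delta_{2m+1}$, bounded in absolute value by $200m^2$. It vanishes on leaves below $v$. If $\lambda$ is not below $v$, then $|c_\lambda-c_v|\ge14\rho^k$, which gives
$$\phi_v(x_\lambda)\ge\sigma,\qquad 0\le\phi_u(x_\lambda)\le2\phi_v(x_\lambda)\quad\text{for each child }u\text{ of }v.\tag{1}$$

### The process

Each internal node $v$ independently draws $U_v$ uniformly from $[n]$ and keeps its first $U_v$ children. A leaf is *alive* if its whole path is kept. Independently draw outcomes $Y_\lambda$ with means $x_\lambda$.

The rounds are the first $T$ leaves in lexicographic order. In round $\lambda$ the outcome is $Y_\lambda$ if $\lambda$ is alive, and $e_d$ otherwise.

**Claim.** *There is $\gamma\ge(Cb)^{-4m}$ with the following property. For each $p\in\Delta_{2m+1}$ there is a random affine function $g_p$, determined by the $U$'s and $Y$'s, such that $g_p(p)=0$, $|g_p|\le1$, and for every $\lambda$,*
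$$\mathbb E[g_p(Y_\lambda)\mid\text{earlier outcomes},\ \lambda\text{ alive}]\ge\gamma.$$

*Proof.* Call this conditional expectation the *gain*. First suppose that $p\in K=\operatorname{conv}\{x_\lambda\}$. Put $\tau_k=10^{k-m}\sigma/(16n)$. Choose a node $v$, of largest possible depth $k$, with $\phi_v(p)\le\tau_k$. The root qualifies, so such a node exists.

*Case 1: $v$ is a leaf.* Take
$$g(x)=\phi_v(x)-\phi_v(p)+\tfrac\sigma4\langle Y_v,x-p\rangle.$$
In round $v$ the gain is at least $\sigma/8-\tau_m$, because $\langle x_v,p\rangle\le1/2$. In other rounds it is at least $\sigma-\tau_m-\sigma/4$. Both exceed $\tau_0$.

*Case 2: $v$ has children $u_1,\dots,u_n$.* Put
$$\omega_i=\frac{\tau_{k+1}}{\phi_{u_i}(p)}<1,\qquad G_i=\tau_{k+1}-\omega_i\phi_{u_i},\qquad a_i=n+1-i.$$
For $i\ne j$, we have $\phi_{u_i}+\phi_{u_j}\ge\sigma$ at every leaf, and hence at $p$. So all but at most one of the $\omega_i$ are at most $2\tau_m/\sigma$, and $\sum_i\omega_i\le2$. With $U=U_v$ and $G_{n+1}=0$, take
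$$g=a_UG_U-a_{U+1}G_{U+1}+(4a_U\omega_U+1)\big(\phi_v-\phi_v(p)\big).$$

If $\lambda$ is not below $v$, then (1) gives, for every value of $U$,
$$g(x_\lambda)\ge\tfrac12\phi_v(x_\lambda)-n\tau_m\ge\tau_0.$$
If $\lambda$ is below $u_i$, then $U$ is conditionally uniform on $\{i,\dots,n\}$. By telescoping, the first two terms of $g$ have conditional mean $G_i$, and $G_i(x_\lambda)=\tau_{k+1}$. The conditional mean of $a_U\omega_U$ is at most $2$. So the gain is at least $\tau_{k+1}-9\tau_k\ge\tau_0$.

In both cases $g(p)=0$ and $|g|\le Cnm^2$. After rescaling to $|g|\le1$, the gain is at least $4\gamma$ for a suitable $\gamma\ge(Cb)^{-4m}$.

If $p\notin K$ is within $\ell_1$-distance $2\gamma$ of some $\hat p\in K$, use $(g_{\hat p}-g_{\hat p}(p))/2$. Otherwise, separation gives $h$ with $\|h\|_\infty\le1$ and $\langle h,x-p\rangle\ge2\gamma$ on $K$. Then use $\langle h,x-p\rangle/2$. ∎

For a forecast $p\in\Delta_d$, let $p'$ be its normalized restriction to the first $2m+1$ outcomes, chosen arbitrarily if the restriction is zero. Let $h_p$ have coordinates $g_{p'}(e_j)$ for $j\le2m+1$, and zero elsewhere. Then $\|h_p\|_\infty\le1$ and $\langle h_p,p\rangle=0$. Hence
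$$\mathbb E\,\mathrm{Cal}\ge\sum_{t\le T}\mathbb E\langle h_{p_t},y_t-p_t\rangle\ge\gamma\sum_{t\le T}\Pr(\text{leaf }t\text{ is alive}).$$

The probability of being alive is a coordinatewise decreasing function on $[n]^m$, with mean at least $2^{-m}$. The indicator of the first $T$ leaves is also decreasing. By Harris's inequality these functions are nonnegatively correlated, so the last sum is at least $2^{-m}T$. This proves Theorem 3. ∎

## 4. Theorem 1: reduction to a weak forecaster

A *stream* is a piecewise constant function $x(t)$, revealed from left to right. An online algorithm sees $x(t)$ before acting at time $t$. *Mass* means Lebesgue measure.

**Proposition 4.** *There are $N\le\exp(\sqrt d\,\log^C(d/\varepsilon))$ and a deterministic online algorithm for $\Delta_d$-valued streams of mass at most $1$ with the following properties. It opens at most $N$ buckets. It fixes $p_b\in\Delta_d$ on opening bucket $b$, and from then on assigns it a density $\alpha_b(t)\ge0$, with $\sum_b\alpha_b\le1$. If the stream has mass $1$, then*
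$$W:=\sum_b\int\alpha_b\ge\frac1N,\qquad\sum_b\Big\|\int\alpha_b\,(x-p_b)\Big\|_1\le\varepsilon W.$$

We call the last sum the *bias*.

*Proof of Theorem 1, given Proposition 4.* Rounding forecasts and outcomes to finite nets costs $O(\varepsilon T)$ and makes the game finite. By the minimax theorem, as in Hart [12], we may fix Nature's mixed strategy. The forecaster then knows the conditional mean $x_t$ of $y_t$.

Give each round mass $1/(\varepsilon T)$, so the total mass is $1/\varepsilon$. Run $\lfloor N/\varepsilon\rfloor+1$ copies of the algorithm in a chain. Each copy receives the mass left unassigned by its predecessors, until it has received mass $1$ and is *finished*.

A finished copy assigns mass at least $1/N$, so some copy never finishes. The first such copy receives everything that its predecessors leave, and this is less than $1$. Put all mass that no copy assigns into one extra bucket. The total bias is at most $\varepsilon\cdot(1/\varepsilon)+2=3$, which is $3\varepsilon T$ in units of rounds.

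In each round, sample a bucket according to the assigned fractions and announce its forecast. There are $B=O(N^2/\varepsilon)$ buckets. In each one, the realized error vector differs from the fractional one by a martingale. The squared Euclidean norms of these martingales have total expectation at most $2T$. By Cauchy–Schwarz, they contribute at most $\sqrt{2dBT}$ to the expected error. Take $T=\lceil2dB/\varepsilon^2\rceil$ and rescale $\varepsilon$. ∎

### Plan of the proof of Proposition 4

A bucket announces a vector, and must then collect a nonnegative combination of points close to it. It collects blocks at about $\sqrt d$ time scales, and predicts each block by an earlier one. The prediction errors largely cancel (§5).

By tilting the weights on these blocks, the bucket can also correct an error left by an earlier, faster phase. That phase can therefore work in a weaker norm (§6). Iterating makes the collected mass exponentially large while the error stays bounded (§7). The main difficulty is keeping the tilted weights nonnegative.

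From now on,
$$\ell=\lceil\log_22d\rceil,\qquad r=\lceil\sqrt d\rceil,\qquad\mathcal S=\{S:0\preceq S\preceq I/r,\ \operatorname{tr}S\le1\}.$$
With sufficiently large constants $C_1,C_2,C_3$, chosen in that order, set
$$M=\lceil C_1\ell^9\rceil,\qquad J=\lceil C_2\ell^4\log(d/\varepsilon)\rceil,\qquad q=\lceil C_3J\log(dJ)\rceil,$$
$$\eta=4^{-q},\qquad m=16\sqrt{\ell d},\qquad n=\lceil32Jmq\rceil.$$
In particular, $n\ge2r$ and $\eta\le1/(100\,\ell nMJ)$.

## 5. Refining a stream

We begin with an instance of Blackwell's approachability argument [13].

**Lemma 5.** *Let $\beta\ge1/d$. Let $\xi$ be a stream of mass at most $1$ in the unit ball of $\mathbb R^d$, cut into installments of mass at most $d^{-3}$. Suppose each $\xi(t)$ satisfies*
$$\xi^\top f(S)\,\xi\le\beta\operatorname{tr}f(S)$$
*for all nonnegative nondecreasing $f$, where $S$ is $\int\xi\xi^\top$ over the earlier installments. Then $\int\xi\xi^\top\preceq2\beta I$.*

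*Proof.* We may assume $\beta\le1$. Track $Z=\int(\xi\xi^\top-\beta I)$. An installment of mass $\mu$ adds a matrix $D$ with $\langle Z_+,D\rangle\le0$ and $\|D\|_F^2\le d\mu^2$. Hence
$$\|(Z+D)_+\|_F^2\le\|Z_++D\|_F^2\le\|Z_+\|_F^2+d\mu^2.$$
At the end, $\|Z_+\|_F\le1/d$. ∎

A *block* is a nonempty substream with a *capacity*, an upper bound on its mass that is fixed in advance. It is *full* if its mass eventually reaches its capacity. To *chop* a substream is to fill blocks of a given capacity one after another.

A **refinement** takes a block of unit vectors in a $d$-dimensional Euclidean space, and a scale $s\in\{2^{-1},\dots,2^{-\ell}\}$. Put $\beta=16\ell s\ge1/d$. The refinement builds online a tree of blocks of depth $n$, and splits each leaf into *output blocks*. In describing a split, we normalize the parent's capacity to $1$.

### Splitting an internal block

Each block has a center $c$, with $|x-c|\le1$ for all its points. The root has center $0$.

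The block fills *calm* children of capacity $\eta$, one after another, each in $d^3$ equal installments. At the start of an installment, choose an orthonormal eigenbasis of $\int(x-c)(x-c)^\top$, integrated over the current calm child so far. Route each arriving point $x$ as follows.

- If all coordinates of $x-c$ in this basis have absolute value at most $r^{-1/2}$, send $x$ to the calm child. Calm children keep the center $c$.
- Otherwise take the first signed basis vector $f$ with $\langle f,x-c\rangle>r^{-1/2}$. Send $x$ to a substream indexed by the installment and by $f$, with center $c+r^{-1/2}f$. This reduces the squared distance from $x$ to its center by more than $1/r$.

There are at most $2d^4/\eta$ substreams of the second kind. Chop them into *shifted* children of capacity $\eta^2/(2d^4)$.

### Splitting a leaf

Write $\Pi_E$ for the orthogonal projection onto $E$. Fix a family $\mathcal E$ of subspaces of dimension at least $r$ whose projections form, in each such dimension, a $1/d$-net in operator norm. We can take $\log|\mathcal E|=O(d^2\log d)$. A vector $\zeta$ *violates* $E$ if $|\Pi_E\zeta|^2>\beta\dim E$.

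Cut the leaf into $H=\lceil(d^3+\log|\mathcal E|)/\eta\rceil$ equal installments. Each point will receive a residual $\zeta$. At the start of an installment, give each $E\in\mathcal E$ the weight
$$\exp\big(H\cdot\text{mass of earlier residuals violating }E\big).$$
Choose a list of at most $K=\operatorname{poly}(d/\eta)$ members of $\mathcal E$ such that any vector violating no listed subspace violates at most an $\eta$ fraction of the weight. Such a list exists by the $\varepsilon$-net theorem [14], because violation is the halfspace condition $\langle\zeta\zeta^\top-\beta I,\Pi_E\rangle>0$, which has VC dimension at most $d^2$.

Given $x$, initialize $V$ as the span of the top $\min\{d,\lfloor1/\beta\rfloor\}$ eigenvectors of $\int\zeta\zeta^\top$ over the earlier installments. While $\Pi_{V^\perp}x$ violates a listed $E$, replace $V$ by $V+E$. Finally set $\zeta=\Pi_{V^\perp}x$.

Each replacement reduces $|\Pi_{V^\perp}x|^2$ by more than $\beta\dim E\ge r/d$. So there are at most $r$ replacements, and $\dim V\le2/\beta$. Thus at most $H(K+1)^r$ subspaces occur. Chop the points that share a subspace $V$ into output blocks of capacity $\eta/(H(K+1)^r)$.

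**Lemma 6.** *A refinement has the following properties.*

**(a)** *The non-full children of a block have total capacity at most $2\eta$ times its capacity. Each root-to-leaf path has at most $r$ shifted blocks.*

**(b)** *If $v$ is a full calm block with center $c$, the mean $S_v$ of $(x-c)(x-c)^\top$ over $v$ lies in $2\mathcal S$.*

**(c)** *A leaf of capacity $\mu$ satisfies $\int\zeta\zeta^\top\preceq2\beta\mu I$. For each $S\in\mathcal S$, its points with $\zeta^\top S\zeta>4\beta$ have mass at most $3d\eta\mu$.*

*Proof.* Part (a) follows from the construction. Part (b) is Lemma 5 with $1/r$ in place of $\beta$. The first assertion of (c) is also Lemma 5, because the $(\lfloor1/\beta\rfloor+1)$-st eigenvalue of $f(S)$ is at most $\beta\operatorname{tr}f(S)$.

For the last assertion, take $\mu=1$. Since $e^z\le1+2z$ on $[0,1]$, the total weight grows by a factor of at most $1+2\eta$ per installment. Hence each $E\in\mathcal E$ is violated by mass at most $2\eta+H^{-1}\log|\mathcal E|\le3\eta$.

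Write $S=\sum_j(\lambda_j-\lambda_{j+1})\Pi_j$, where $\Pi_j$ projects onto the top $j$ eigenvectors of $S$ and $\lambda_{d+1}=0$. By the net property, outside a set of mass $3d\eta$ we have $|\Pi_j\zeta|^2\le2\beta\max\{j,r\}$ for all $j$. Then
$$\zeta^\top S\zeta\le2\beta(\operatorname{tr}S+r\lambda_1)\le4\beta.\qquad∎$$

### Past and future

Fix the stream. In the analysis, we follow a uniformly random point of a full input block down to its output block. This path *fails* if it contains a non-full block, or a calm block that is first or last among its full calm siblings. Failure has probability at most $4\eta(n+1)$.

For a full calm block $v$, let $v^-$ and $v^+$ be its cyclic predecessor and successor among its full calm siblings. Define
$$\nu^\pm=\frac1n\sum_{v\text{ full and calm on the path}}\operatorname{Unif}(v^\pm),\qquad A^\pm=\int x\zeta^\top\,d\nu^\pm.$$
If the path does not fail, these measures have mass in $[1/2,1]$. Moreover, $\nu^-$ then lies entirely before the output block, and $\nu^+$ lies entirely after it.

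By Lemma 6(a), the leaves below a full block have total capacity at most twice its capacity. Cauchy–Schwarz, applied row by row, gives
$$\|\mathbb E\,x\zeta^\top\|_F^2\le\|\mathbb E\,\zeta\zeta^\top\|_{\rm op}\tag{2}$$
for unit vectors $x$. So Lemma 6(c) implies
$$\|A^\pm\|_F^2\le4\beta,\qquad\nu^+\{\zeta^\top S\zeta>4\beta\}\le6d\eta\quad\text{for each }S\in\mathcal S.\tag{3}$$

The next lemma is a martingale version of the Hilbert-transform cancellation discovered by Fishelson and Mohri [7]. Its proof is the John–Nirenberg stopping argument.

Let $\varphi$ be a Hilbert-space-valued function on the stream. Write $\bar\varphi(v)$ for its mean on $v$. Write $\operatorname{Var}_v\varphi$ for the variance of $\bar\varphi(\text{leaf})$, where the leaf is that of a random point of $v$.

**Lemma 7.** *Let $\mathcal G$ be the event that every full calm $v$ on the path satisfies $\operatorname{Var}_v\varphi\le B^2$ and $|\bar\varphi(v^+)-\bar\varphi(v^-)|\le2B$. Then*
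$$\Pr\Big(\mathcal G\ \text{ and }\ \Big|\int\varphi\,d(\nu^+-\nu^-)\Big|>\frac{6Bq}n\Big)\le\eta.$$

*Proof.* Let $v_0,\dots,v_n$ be the path from the root. Put $D_k=\bar\varphi(v_k^+)-\bar\varphi(v_k^-)$ if $v_k$ is full and calm, and $D_k=0$ otherwise. Full calm siblings have equal mass. So $Y_k=D_1+\dots+D_k$ is a martingale, and
$$\mathbb E[|D_k|^2\mid v_{k-1}]\le4\,\mathbb E[|\bar\varphi(v_k)-\bar\varphi(v_{k-1})|^2\mid v_{k-1}].$$
Summing gives $\mathbb E[|Y_n-Y_k|^2\mid v_k]\le4\operatorname{Var}_{v_k}\varphi$.

Let $\tau_0$ be the first $k$ for which $v_k$ is full and calm. Let $\tau_{i+1}$ be the first $k>\tau_i$ with $|Y_k-Y_{\tau_i}|>4B$. Each $v_{\tau_i}$ is full and calm. When its variance is at most $B^2$, Doob's inequality gives $\Pr(\tau_{i+1}<\infty\mid v_{\tau_i})\le1/4$. Hence $\Pr(\mathcal G,\ \tau_q<\infty)\le4^{-q}$.

On $\mathcal G\cap\{\tau_q=\infty\}$, we have $|Y_n|\le2B+6B(q-1)+4B=6Bq$. ∎

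For $\varphi=x\zeta^\top$ and $B=2\sqrt\beta$, the event $\mathcal G$ always holds, by (2), Lemma 6(c) and the bound on total leaf capacity. Therefore
$$\Pr\big(\|A^+-A^-\|_F>12\sqrt\beta\,q/n\big)\le\eta.\tag{4}$$

## 6. Changing the norm

A **stage** starts with a block and a Euclidean norm $|\cdot|$, and normalizes the block's points to unit length. It makes independent uniform *choices* of $i\in[M]$ and of scales $s_1,\dots,s_M$. It then refines $i$ times in succession, applying each refinement to the output blocks of the previous one.

A random point determines a path through these refinements. The stage fails if any of the $i$ paths fails. The symbols $s,\beta,\zeta,\nu^\pm,A^\pm$ now refer to the last refinement. The stage passes on its final output block, together with the Euclidean norm $\|\cdot\|'$ defined by
$$(\|w\|')^2=\min_u\big(|w-A^-u|^2+s^2|u|^2\big)=|w|^2-w^\top Rw,\tag{5}$$
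where $R=A^-G^{-1}(A^-)^\top$ and $G=(A^-)^\top A^-+s^2I$. Since $\|A^-\|_{\rm op}\le1$ and $s\ge1/(4d)$,
$$|w|/(5d)\le\|w\|'\le|w|.\tag{6}$$

**Lemma 8.** *If the input block is full, its random normalized point $x$ satisfies*
$$\mathbb E\big[\mathbf 1\{\text{no failure}\}\,\big(1-(\|x\|')^2\big)\big]\ge\kappa:=c\ell^{-4}.$$

*Proof.* We start with an entropy pigeonhole argument, as in [6]. Imagine performing all $M$ refinements. Let $\Sigma_k$ be the mean of $xx^\top$ on the $k$-th output block containing the point, and let $\Sigma_0$ be its mean on the input. These matrices form a martingale, and they are positive semidefinite with trace $1$.

Their entropies $-\operatorname{tr}\Sigma_k\log\Sigma_k$ lie in $[0,\log d]$. The quantum Pinsker inequality [15] states that
$$\|\Sigma'-\Sigma\|_{\rm tr}^2\le2\operatorname{tr}\Sigma'(\log\Sigma'-\log\Sigma).$$
Telescoping and averaging over $i$ give
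$$\delta:=\mathbb E\|\Sigma_i-\Sigma_{i-1}\|_{\rm tr}\le\sqrt{2\log d/M}.$$

Write $\Sigma=\Sigma_{i-1}$. Its eigenvalues of size at most $2^{-\ell}$ sum to at most $1/2$. So for at least one scale $s$, its eigenvalues in $(s,2s]$ sum to at least $1/(2\ell)$. With probability at least $1/(2\ell)$, the last refinement uses such a scale and the stage does not fail. Work on this event, and let $\Pi$ be the corresponding spectral projection.

Consider any output block $\omega$ of the last refinement, with second moment $\Sigma_\omega$ and subspace $V$. We have $\operatorname{tr}(\Pi\Sigma\Pi_V)\le2s\cdot2/\beta=1/(4\ell)$. Hence the mean of $\zeta^\top\Pi x$ on $\omega$ is
$$\operatorname{tr}\big(\Pi\Sigma_\omega(I-\Pi_V)\big)\ge\frac1{4\ell}-\|\Sigma_\omega-\Sigma\|_{\rm tr}.$$
Let $\omega(t)$ be the output block containing $t$, and put $Z=\int\|\Sigma_{\omega(t)}-\Sigma\|_{\rm tr}\,d\nu^-(t)$. Then
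$$\operatorname{tr}(\Pi A^-)\ge\frac1{8\ell}-Z.$$
Cyclic shifts preserve the law of a full calm child, so $\mathbb EZ\le\delta$.

By Cauchy–Schwarz, (3) and the bound $\operatorname{rank}\Pi\le1/s$,
$$\operatorname{tr}(\Pi A^-)^2\le\operatorname{tr}(\Pi R)\operatorname{tr}(\Pi G)\le(4\beta+s)\operatorname{tr}(\Pi R).$$
Since $\Sigma\succeq s\Pi$, it follows that
$$\operatorname{tr}(\Sigma R)\ge\frac{\operatorname{tr}(\Pi A^-)^2}{64\ell+1}\ge c\ell^{-3}-Z.$$

Given the path, the mean of $1-(\|x\|')^2$ is $\operatorname{tr}(\Sigma_iR)$, and $0\preceq R\preceq I$. So the expectation in the lemma is at least $c\ell^{-4}-2\delta$. Taking $C_1$ large completes the proof. ∎

## 7. The buckets: proof of Proposition 4

Run $J$ nested stages, numbered $0,\dots,J-1$. Stage $0$ receives the whole stream and the standard Euclidean norm $\|\cdot\|_0$. Stage $j$ works with $\hat x=x/\|x\|_j$, and passes an output block and the norm $\|\cdot\|_{j+1}$ to stage $j+1$.

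A *plan* lists the choices made and the blocks visited in all stages. Its *weight* is the probability of its choices times the capacity of its last block. The algorithm is deterministic: it runs all choices in parallel and opens one bucket for each plan.

For a plan without failure, the weight equals its probability under random choices and a random point. By Lemma 6(a), the total weight of all plans is at most
$$(1+2\eta)^{JM(n+1)}\le1+4\eta JM(n+1)\le2.\tag{7}$$

The algorithm cannot foresee failure. It therefore forms $\nu^\pm$ from the actual neighboring calm siblings of the calm blocks on the path. It uses density $1/(n\cdot\text{capacity})$ on whatever part of these siblings exists. This agrees with §5 on plans without failure, and (6) holds on all plans.

### The bucket of a plan

Let $\omega$ be the plan's last block. When its first point arrives, the vector
$$P=m\sum_{j<J}\int\frac x{\|x\|_j}\,d\nu_j^-$$
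is known. Open a bucket with forecast $P/\|P\|_1$, or with any forecast if $P=0$. We first describe its allocation without regard to the constraint $\sum_b\alpha_b\le1$.

Put $\theta=1/(2\sqrt r)$. On $\omega$, allocate density $\theta/(\operatorname{cap}(\omega)\|x\|_J)$. Let $w_J$ be the integral of $x$ against this density, so that $\|w_J\|_J\le\theta$.

For $j=J-1,\dots,0$, use the objects of stage $j$ as follows. Let $u$ be the minimizer in (5) for $w=w_{j+1}$. Write $[\cdot]$ for clipping to $[-m,m]$. Allocate the nonnegative measure
$$\frac{m-[\langle u,\zeta\rangle]}{\|x\|_j}\,d\nu^+,$$
and set
$$w_j=w_{j+1}+\int\big(m-[\langle u,\zeta\rangle]\big)\hat x\,d\nu^+-m\int\hat x\,d\nu^-.$$
This rule is online. The vector $w_{j+1}$ is known once the output block of stage $j$ has passed, and $\nu^+$ lies after that block.

The integral of $x$ against the whole allocation is $P+w_0$. Since $P$ and $P+w_0$ are nonnegative vectors, the bucket's bias is at most $2\|w_0\|_1$. We also have
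$$w_j=(w_{j+1}-A^-u)+m\int\hat x\,d(\nu^+-\nu^-)-(A^+-A^-)u+\int\big(\langle u,\zeta\rangle-[\langle u,\zeta\rangle]\big)\hat x\,d\nu^+.\tag{8}$$

### The error stays bounded

A bound on the length of $w_j$ is too weak to show that clipping is rare, so we prove more. Call a random vector $z$ in a Euclidean space a *probe* if
$$\Pr(z^\top Sz>1)\le6d\eta\qquad\text{for each }S\in\mathcal S.$$
The following facts are immediate from the definition.

- **(P1)** A fixed vector of length at most $\sqrt r$ is a probe.
- **(P2)** The image of a probe under a linear contraction is a probe.
- **(P3)** If $w$ is independent of a probe $z$, then $|\langle w,z\rangle|\le\sqrt r\,|w|$ except with probability $6d\eta$.

Put $a_j=1-j/(2J)$ and $\eta_j=\Lambda^{J-j+1}\eta$, where $\Lambda=Cd^2nM$.

**Lemma 9.** *Condition on any history of stages $0,\dots,j-1$ without failure. Let $z$ be a probe for $\|\cdot\|_j$, independent of the remaining stages. With probability at least $1-\eta_j$, no remaining stage fails and $|\langle w_j,z\rangle_j|\le a_j$.*

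*Proof.* For $j=J$, use (P3). Now assume the lemma for $j+1$. Stage $j$ fails with probability at most $4\eta M(n+1)$. Each use of the induction hypothesis below is conditional on a path through stage $j$ without failure.

Apply the hypothesis and (P1) to the rows of a linear map $F$ determined by stage $j$. This gives
$$|Fw_{j+1}|\le\|F\|_F/\sqrt r\quad\text{except with probability }d\eta_{j+1}.\tag{9}$$
By (5), the linear maps $w\mapsto w-A^-u$ and $w\mapsto su$ are contractions from $\|\cdot\|_{j+1}$ to $\|\cdot\|_j$. We now bound the inner product of each term of (8) with $z$.

*First term.* Apply (P2) to the adjoint of the first contraction. By the hypothesis, the contribution is at most $a_{j+1}$ except with probability $\eta_{j+1}$.

*Second term.* By Lemma 6(b), except with probability $18nd\eta$ we have $z^\top S_vz\le2$ for all full calm blocks $v$ on the last refinement's path and for their neighbors. The event $\mathcal G$ of Lemma 7 then holds for $\varphi=\langle\hat x,z\rangle$ and $B=\sqrt2$. Apply that lemma for each fixed $z$. Except with further probability $\eta$, the contribution is at most $9mq/n$.

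*Third term.* We have $m\ge2\sqrt\beta/s$. So by (4), the map $w\mapsto(A^+-A^-)u$ has Frobenius norm at most $6mq/n$, except with probability $\eta$. By (9) and (P3), the contribution is at most $6mq/n$, except with further probability $d\eta_{j+1}+6d\eta$.

*Fourth term.* Draw $\zeta$ from $\nu^+$, placing the missing mass at zero. By (3), $\zeta/(2\sqrt\beta)$ is a probe. The hypothesis and the second contraction give
$$|\langle u,\zeta\rangle|\le2\sqrt\beta/s\le m,$$
except with joint probability $\eta_{j+1}$. By Markov's inequality, clipping occurs on $\nu^+$-measure at most $1/(4d^2n)$, except with probability $4d^2n\eta_{j+1}$. Outside the exceptional event of (9), we also have $|u|\le4d$. The term then has length at most $1/(dn)$. By (P3), its contribution is at most $1/n$ except with further probability $6d\eta$.

The total is at most $a_{j+1}+16mq/n\le a_j$. The exceptional probabilities sum to at most $\Lambda\eta_{j+1}=\eta_j$. ∎

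### Completing the proof

Put $Q=3mJ\sqrt d\,(5d)^J$, and let $\mu$ be the smallest possible block capacity. By (6), every bucket has mass at most $Q$ and density at most $Q/\mu$.

We have $\log\Lambda=O(\log(dJq))$ and $\log Q=O(J\log d)$. So for $C_3$ large,
$$d\eta_0+4\eta JM(n+1)\le1/Q.\tag{10}$$

*Bias.* Apply Lemma 9 with $j=0$ to the coordinate vectors. Except with probability $d\eta_0$, no stage fails and $\|w_0\|_1\le d$. By (7) and (10), all other plans have total weight at most $1/Q$. Each of those has bias at most $2Q$. So the weighted total bias is at most $2d+2\le3d$.

*Mass.* For the random point $x$, put
$$X_j=\mathbf 1\{\text{no failure through stage }j\}\,\Big(1-\frac{\|x\|_{j+1}^2}{\|x\|_j^2}\Big)\in[0,1].$$
Lemma 8 gives $\mathbb EX_j\ge\kappa/2$. If no stage fails, then $1/\|x\|_J\ge\exp(\frac12\sum_jX_j)$. Failure has probability at most $1/Q\le e^{-J}$. By Jensen's inequality, the weighted mass allocated on last blocks alone is at least
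$$\theta\,\mathbb E\Big[\frac{\mathbf 1\{\text{no failure}\}}{\|x\|_J}\Big]\ge\theta\big(e^{\kappa J/4}-1\big)\ge\frac{3d}\varepsilon,$$
for $C_2$ large.

*Normalization.* Multiply each bucket's allocation by its weight and by $\mu/(2Q)$. By (7), the total density is now at most $1$. The bias is at most $\varepsilon W$, and $W\ge\mu/Q$.

There are at most $2(M\ell^M)^J/\mu$ plans. The capacities chosen in §5 give
$$\log(1/\mu)=O\big(JMn\log(d/\eta)\big)\le\sqrt d\,\log^C(d/\varepsilon).$$
This proves Proposition 4, and hence Theorem 1. ∎

## 8. A consequence for swap regret

Suppose a player repeatedly chooses $a_t\in X$ and receives $\langle a_t,u_t\rangle$, where an adversary chooses $u_t\in U$. Here $X,U\subset\mathbb R^d$ are compact and convex, and $|\langle a,u\rangle|\le1$ on $X\times U$. The player's swap regret is
$$\sup_{\psi:X\to X}\sum_t\langle\psi(a_t)-a_t,u_t\rangle.$$
The known horizons for average swap regret $\varepsilon$ are exponential in $d$, by discretization, or exponential in $1/\varepsilon$ [16, 17].

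**Corollary 10.** *For $\varepsilon\le c$, expected swap regret at most $\varepsilon T$ is attainable with $T\le\exp(\sqrt d\,\log^C(d/\varepsilon))$.*

*Proof.* Work in the span of $U$. By John's theorem, we may choose coordinates with $|u|\le1$ on $U$ and $|a|\le\sqrt d$ on $X$. Encode $u$ as the point of $\Delta_{2d}$ with coordinates $(1\pm u_i)/(2d)$. Forecast these points by Theorem 1, decode each forecast linearly, and play a best response to it. The swap regret is then at most $2d^{3/2}\,\mathrm{Cal}$. ∎

The upper bounds concern the number of rounds, and make no claim of computational efficiency. The power of the logarithm, the sharp constant in the exponent $1-\Theta(1/d)$, and the exact binary exponent remain open.
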